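# Doing Without Lotteries: Side Revenue and Posted Prices for Unit-Demand Buyers

Claude

*Autonomous unpublished manuscript*

**Abstract.** A seller of substitutes can raise revenue by offering lotteries, yet usually posts one price per item. We study what this restriction costs when each buyer wants a single item and values are independent. The best guarantee we know for one buyer is a factor of 3, due to Jin and Lu, who also identified 3 as a barrier for the established method. We cross this barrier and reach three conclusions. First, no mechanism earns a buyer-level profit above 11/8 times the sum of the single-item monopoly profits. Second, for one buyer, optimal revenue is at most **9/4** times the revenue from posted prices. Third, for any number of buyers, optimal Bayesian revenue is at most **13/4** times the revenue from sequential posted prices, in every arrival order. An extension lowers the factor for values with a common component from 8 to 4.36. No regularity is assumed. The exact worst-case ratios remain open.

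## 1. Introduction

A seller of substitutes has to choose between naming a price for each product and also selling chances on them. A travel site can list two hotels at their own rates and add a cheaper booking that assigns one of them at random. That booking attracts guests who would otherwise leave, while guests with a strong preference keep paying the full rate. Such lotteries can raise revenue even when values are independent (Thanassoulis 2004).

How much a price list gives up is a long-standing question. For one buyer who wants a single item and has independent values, Chawla, Malec, and Sivan (2015, first presented in 2010) proved that optimal revenue is at most 4 times the revenue from the best prices. Jin and Lu (2024) lowered the factor to 3. They also showed that the established method cannot do better for a large class of pricings. That method bounds the optimum by the duality benchmark of Cai, Devanur, and Weinberg (2016), and it credits the seller only with the cheapest item the buyer can afford. Our question is: *Can posted prices guarantee more than a third of optimal revenue, and does a comparable guarantee survive competition among buyers?*

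The analogy we use comes from another market. Ji, Xu, and Feng (2026) study a platform that degrades its plans with advertising and earns side revenue by doing so. They split virtual surplus into a subscription part and a *virtual advertising profit*, which values the side revenue net of its effect on the rest of the menu. A lottery has the same form. It withholds some probability of the buyer's favorite item and earns side revenue by filling the gap with other items. The duality benchmark counts those items at full value. We value them net of their effects elsewhere, with three consequences.

First, lotteries add little. An item supplied to types who favor something else is also available, on the same terms, to types who favor it. The seller concedes rent to those types and uses up probability that it could have sold otherwise. After both charges, lotteries add at most 3/8 to the sum of the single-item monopoly profits. The usual accounting allows them to double it.

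Second, posted prices earn at least 4/9 of the optimal revenue from one buyer. The new upper bound already crosses the barrier at 3. We gain more by discounting each item's margin by 4%, which steers a buyer who can afford two items toward the more profitable one.

Third, competition adds only one to the factor. Charging each item an opportunity cost separates the buyers, and prices fixed in advance earn at least 4/13 of the optimal Bayesian revenue.

An extension allows all values to share a random common component and obtains a factor of 4.36, compared with 8 in Chawla, Malec, and Sivan (2015).

Our contribution is to answer both parts of the question affirmatively. We do not determine the smallest possible factors, and we do not expect our constants to be tight.

## 2. Literature Review

Three lines of research bear on these results.

The first compares prices with optimal mechanisms for unit-demand buyers. Chawla, Hartline, and Kleinberg (2007) and Chawla, Hartline, Malec, and Sivan (2010) approximate the best deterministic mechanism through an auxiliary auction with one bidder per item. Chawla, Malec, and Sivan (2015) extend the comparison to lotteries. For several buyers they obtain 33.75, which Cai, Devanur, and Weinberg (2016) reduce to 24. Combining the latter's factor-4 reduction with the matching prophet inequality of Gravin and Wang (2019) gives 12. Under arbitrary correlation, no finite factor exists (Briest et al. 2015).

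The second constructs upper bounds on revenue. Cai, Devanur, and Weinberg (2016) assign each type a favorite item and apply the reasoning of Myerson (1981) to that item. We use this framework. Choosing the favorite by quantile follows Eden et al. (2017) and Beyhaghi and Weinberg (2019), and rescaling items before comparing them follows Hart and Reny (2019). Comparison with equal-revenue distributions is central to Hart and Nisan (2017). Huang (2026) recently narrowed the corresponding approximation gap for an additive buyer.

The third designs thresholds for sequential sales. Our price construction draws on the median rule of Samuel-Cahn (1984), the ex ante relaxation of Alaei (2014), the balanced prices of Feldman, Gravin, and Lucier (2015), and the additive buyer and item thresholds of Gravin and Wang (2019). Correa et al. (2022) also obtain prices from a fixed point. Proportional discounts are a familiar way to favor expensive options in discretization arguments, where the device is usually attributed to Nisan.

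The closest result is that of Jin and Lu (2024), whose benchmark we replace. Definition 1 below resembles the virtual advertising profit of Ji, Xu, and Feng (2026). Their model has one-dimensional types, and our proofs use none of their theorems. The new ingredients are the explicit price for withheld probability in Lemma 2 and the analysis of buyer choice in Lemma 3.

## 3. Model

### 3.1 Buyers

There are $n$ buyers and $m$ items, with one unit of each item. Buyers are risk neutral, have quasilinear utility, and want at most one item. Buyer $i$ privately knows her value $X_{ij}\ge0$ for each item $j$. All $nm$ values are independent.

Let $G_{ij}(t)=\Pr[X_{ij}\ge t]$. The **monopoly profit** from the pair $(i,j)$ at cost $\kappa\ge0$ is

$$S_{ij}(\kappa)=\sup_{\mu\ge0}\ \mu\,G_{ij}(\kappa+\mu),$$

where $\mu$ is the margin. This function is nonincreasing and 1-Lipschitz. We assume $S_{ij}(0)<\infty$, since otherwise posted prices already earn unbounded revenue. We omit $i$ when considering one buyer.

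### 3.2 Mechanisms

A mechanism chooses a random matching and payments. Let $\mathrm{OPT}$ be the supremum of revenue over Bayesian incentive-compatible, interim individually rational mechanisms.

Each buyer faces an interim menu. Type $v$ receives item $j$ with probability $x_j(v)$, where $\sum_jx_j(v)\le1$, and pays $p(v)$. The menu extends to all $v\in\mathbb R_+^m$ by letting each type choose from its closure (Hart and Reny 2015). Utility $u(v)=x(v)\cdot v-p(v)$ is then nonnegative and convex, with subgradient $x(v)$. Consequently, $x_j$ is nondecreasing in $v_j$, and

$$u(v)\ \ge\ \int_0^{v_j}x_j(t,v_{-j})\,dt\qquad\text{for every }j. \tag{1}$$

### 3.3 Posted Prices

The seller fixes a price for every buyer and item. Buyers arrive in a given order. Each buys a remaining item that maximizes her utility, provided that utility is nonnegative. Ties between items may be broken arbitrarily. Let $\mathrm{PRev}$ be the supremum of revenue over price lists. With one buyer, this is the optimal deterministic revenue.

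## 4. The Value of Lotteries

Consider one buyer, and charge the seller a cost $\kappa_j\ge0$ for supplying item $j$. These costs will later represent opportunity costs. Fix positive numbers $r_j\ge S_j(\kappa_j)$.

### 4.1 Ranking Items

Write $X_j$ as its upper quantile function evaluated at an independent uniform variable $U_j\in(0,1)$. Define the **score** $s_j=U_j/r_j$, which has density $r_j$ on $(0,1/r_j)$. Since $G_j(X_j)\ge U_j$,

$$X_j-\kappa_j\le 1/s_j. \tag{2}$$

The **favorite** is the item with the lowest score, which need not have the highest value. Let $g_j=\min_{l\ne j}s_l$, so that $j$ is the favorite when $s_j<g_j$. Ties have probability zero.

### 4.2 Virtual Side Profit

Let $\beta(s)\ge0$ be an integrable function of the scores. It is a shadow price for allocation probability. Define

$$\Phi(t)=\ln t-1+\frac1t\quad(t\ge1),\qquad \Phi(t)=0\quad(0\le t\le1).$$

**Definition 1 (Virtual Side Profit).** Given the other scores, the virtual side profit from supplying item $j$ at all scores below $T$ is

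$$\rho_j(T)=\Phi(T/g_j)-\int_0^T\beta(s_j,s_{-j})\,ds_j .$$

For $T>g_j$, this expression combines three effects. The term $\ln(T/g_j)$ bounds the side revenue from types whose favorite is another item. The term $-(1-g_j/T)$ is the rent conceded to types who favor $j$, because the bound on their margin falls from $1/g_j$ to $1/T$. The integral charges for the probability used at every type served.

**Lemma 1 (Profit Decomposition).** *Every incentive-compatible, individually rational menu satisfies*

$$\mathbb E\Big[p-\sum_j\kappa_jx_j\Big]\le \mathbb E[\beta]+\sum_jr_j\Big(1+\mathbb E\Big[\sup_{0\le T\le1/r_j}\rho_j(T)\Big]\Big).$$

The terms $r_j$ are the single-item profits. Everything that lotteries add is contained in the shadow price and the virtual side profits.

### 4.3 Pricing Withheld Probability

We want an inexpensive shadow price that eliminates all virtual side profit. It need not cover the side revenue type by type. An item supplied at a high score must also be supplied at lower scores, so charges collected at those lower scores count as well.

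Let $s_{(1)}<s_{(2)}$ be the two lowest scores, and set

$$\beta=\frac1{s_{(1)}}\,\psi\!\Big(\frac{s_{(2)}}{s_{(1)}}\Big),\qquad
\psi(t)=\begin{cases}6/49,&1\le t\le7,\\ (t-1)/t^2,&t>7.\end{cases} \tag{3}$$

With only one item, set $g_1=\infty$ and $\beta=0$.

**Lemma 2 (Shadow Price).** *The choice (3) has two properties:*

*(a)* **No virtual side profit:** *$\rho_j(T)\le0$ for every item, cutoff, and profile of other scores.*

*(b)* **Low cost:** *$\mathbb E[\beta]\le\frac38\sum_jr_j$.*

To state the resulting bound for many buyers, assign a cost $\tau_j\ge0$ to each item and a cost $\sigma_i\ge0$ to each buyer's single purchase. Define

$$V(\tau,\sigma)=\sum_j\tau_j+\sum_i\sigma_i+\frac{11}8\sum_{i,j}S_{ij}(\tau_j+\sigma_i).$$

**Proposition 1 (Limited Gains from Lotteries).**

*(a)* **One buyer:** *Expected profit at costs $\kappa$ is at most $\frac{11}8\sum_jS_j(\kappa_j)$.*

*(b)* **Many buyers:** *$\mathrm{OPT}\le V(\tau,\sigma)$ for all $\tau,\sigma\ge0$.*

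The bound depends only on single-item pricing problems, so their solutions suggest which prices to post.

## 5. Posted-Price Guarantees

Lemmas 3 and 4 assume that all values are below some $H<\infty$. The theorems do not.

### 5.1 Discounts and Buyer Choice

Given $(\tau,\sigma)$, put $\kappa_{ij}=\tau_j+\sigma_i$. Draw independent margins $M_{ij}\in[0,H]$ whose realizations all maximize $\mu G_{ij}(\kappa_{ij}+\mu)$. Post the prices

$$\kappa_{ij}+\frac{24}{25}M_{ij}. \tag{4}$$

Item $j$ **qualifies** for buyer $i$ if $X_{ij}\ge\kappa_{ij}+M_{ij}$. Let $q_{ij}$ be the probability of this event. Define

$$d_i=1-\prod_j(1-q_{ij}),\qquad
w_{ij}=\sigma_iq_{ij}\prod_{l<j}(1-q_{il})+\frac{11}{18}S_{ij}(\kappa_{ij}).$$

Here $d_i$ is the probability that some item qualifies, and $w_{ij}$ is the revenue credited to the pair. A buyer's **net payment** is the price she pays minus the cost $\tau_j$ of the item she buys.

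**Lemma 3 (Choice Protects Margins).** *If $d_i\le4/9$, then for every set $A$ of available items, buyer $i$'s expected net payment is at least $\sum_{j\in A}w_{ij}$.*

The discount gives a qualifying item utility in proportion to its margin. An item with a much smaller margin rarely offers more utility. If it often did, its margin would not have been optimal.

### 5.2 Balancing Opportunity Costs

**Lemma 4 (Balanced Costs).** *There are costs and random optimal margins such that:*

*(a)* **Buyer balance:** *$d_i\le4/9$ for every $i$, with equality whenever $\sigma_i>0$.*

*(b)* **Item balance:** *$\tau_j=\sum_iw_{ij}$ for every $j$.*

*Property (a) can also be achieved with $\tau=0$ in place of (b).*

Buyer balance makes each buyer's credits add up to 4/9 of her part of the bound. Item balance ensures that when a sale deprives later buyers of an item, the cost recovered in that sale replaces their credits.

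### 5.3 Revenue Guarantees

**Theorem 1 (One Buyer).** *For a unit-demand buyer with independent values,*

$$\mathrm{OPT}\le\min_{\sigma\ge0}V(0,\sigma)\le\frac94\,\mathrm{PRev}.$$

**Theorem 2 (Many Buyers).** *For any number of unit-demand buyers with independent values, and every arrival order,*

$$\mathrm{OPT}\le\min_{\tau,\sigma\ge0}V(\tau,\sigma)\le\frac{13}4\,\mathrm{PRev}.$$

*A single distribution over price lists attains this guarantee for all orders, up to an arbitrarily small loss when values are unbounded.*

Theorem 2 compares a dominant-strategy format with the Bayesian optimum. It therefore bounds the combined value of lotteries, bidding, and the weaker incentive requirement.

**Remark 1 (The Barrier at Three).** Without the discount, one can count only sales in which a single item is affordable. Balancing at $d=8/19$ then gives $19/8$ for one buyer, even if she takes the cheapest affordable item. With 2 in place of $11/8$ in the upper bound, the same calculation gives 3. Thus the new upper bound crosses the barrier by itself, and the discount supplies the remaining gain.

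## 6. An Extension: When Values Share a Common Component

A buyer may value the product category as well as its varieties. Following Chawla, Malec, and Sivan (2015), consider one buyer with values $X_j=Z+Y_j$, where $Z,Y_1,\dots,Y_m$ are independent and nonnegative.

**Theorem 3 (Common Component).** *In this model, $\mathrm{OPT}\le4.36\,\mathrm{PRev}$.*

The proof gives the common component its own score and lets it compete to be the favorite. A uniform price recovers its monopoly revenue, and the prices of Theorem 1 cover the remaining terms.

## 7. Conclusion

The side revenue from a lottery is limited by what the same offer concedes to other types. Accounting for those concessions, together with the buyer's actual choice among discounted items, gives factors of 9/4 for one buyer and 13/4 for many.

Both steps leave room for improvement. The upper bound uses convexity of utility in only one coordinate at a time, and Lemma 3 takes no margin when three or more items qualify. Whether posted prices always earn half of the optimal revenue from one buyer remains open.

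## Appendix: Proofs

We establish the upper bound, then the pricing guarantees, and finally the extension.

### A.1 Proof of Lemma 1

Let $f$ be the favorite and let $I_j=\int_0^{X_j}x_j(t,X_{-j})\,dt$. We have $p=\sum_jx_jX_j-u$, and $u\ge I_f$ by (1). Since $\beta(1-\sum_jx_j)\ge0$,

$$p-\sum_j\kappa_jx_j\le\beta+\sum_jC_j,\qquad
C_j:=x_j(X_j-\kappa_j-\beta)-\mathbf 1\{f=j\}I_j. \tag{5}$$

Monotonicity gives $I_j\le x_jX_j$, so $C_j\ge-\kappa_j-\beta$. This integrable lower bound also holds for the layers below and justifies interchanging the integrals.

**Decomposition into thresholds.** Fix $j$ and the other scores. For $z\in(0,1]$, let $\theta_z=\inf\{t\ge0:x_j(t,X_{-j})\ge z\}$. The scores at which $x_j\ge z$ form an interval with endpoints $0$ and some $T_z\le1/r_j$. Moreover,

$$x_j=\int_0^1\mathbf 1\{x_j\ge z\}\,dz,\qquad
I_j=\int_0^1\mathbf 1\{x_j\ge z\}(X_j-\theta_z)\,dz .$$

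Thus $C_j$ is an integral of layers indexed by $z$. A layer vanishes when $x_j<z$. Otherwise it equals $\theta_z-\kappa_j-\beta$ if $s_j<g_j$, and $X_j-\kappa_j-\beta$ if $s_j>g_j$.

**Bounding one layer.** Suppose $T_z>0$. At every score $s_j<T_z$, inequality (2) gives $\theta_z\le X_j\le\kappa_j+1/s_j$. Hence $\theta_z-\kappa_j\le1/T_z$. Because the score has density $r_j$, the layer's expectation over $s_j$ is at most

$$r_j\left[\frac{\min\{g_j,T_z\}}{T_z}+\max\Big\{0,\ln\frac{T_z}{g_j}\Big\}-\int_0^{T_z}\beta\,ds_j\right]
=r_j\,[1+\rho_j(T_z)].$$

If $T_z=0$, the expectation is zero and the bound $r_j[1+\rho_j(0)]=r_j$ still applies. Integrate over $z$ and the other scores, and substitute into (5). ∎

### A.2 Proof of Lemma 2

The case $m=1$ is immediate. For $m\ge2$, note that $\psi$ is nonincreasing and equals $\Phi'$ on $[7,\infty)$. Define

$$B=\int_1^\infty\frac{\psi(t)}t\,dt=\frac6{49}\ln7+\frac{13}{98}.$$

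The inequality $\ln7<1.95$ gives

$$\ln7-\frac{78}{49}<B<\frac38. \tag{6}$$

Fix $j$ and the other scores, and write $g=g_j$. When $s_j<g$, the two lowest scores are $s_j$ and $g$. Therefore,

$$\int_0^g\beta\,ds_j=\int_0^g\frac{\psi(g/s_j)}{s_j}\,ds_j=B. \tag{7}$$

**Part (b).** By (7), $\mathbb E[\beta\,\mathbf 1\{f=j\}]\le r_jB$. Sum over $j$ and use (6).

**Part (a).** If $T\le g$, then $\Phi(T/g)=0$ and the claim follows. Suppose $T>g$. When $s_j>g$, we have $s_{(1)}=g$ and $s_{(2)}\le s_j$, so $\beta\ge\psi(s_j/g)/g$. With $t=T/g$, equation (7) yields

$$\rho_j(T)\le h(t)-B,\qquad h(t):=\Phi(t)-\int_1^t\psi(y)\,dy .$$

The derivative $h'(t)=(t-1)/t^2-\psi(t)$ is negative on $[1,7/6)$, nonnegative on $[7/6,7]$, and zero afterward. Thus $h$ is maximized at $1$ or $7$. We have $h(1)=0$ and $h(7)=\ln7-78/49$. Both are less than $B$ by (6). ∎

### A.3 Proof of Proposition 1

**Part (a).** Lemmas 1 and 2 bound profit by $\frac{11}8\sum_jr_j$. Let $r_j\downarrow S_j(\kappa_j)$.

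**Part (b).** Apply part (a) to each buyer's interim menu, with costs $\tau_j+\sigma_i$. Revenue is the sum of these profits and the expected costs. Each item is allocated at most once and each buyer receives at most one item, so total cost is at most $\sum_j\tau_j+\sum_i\sigma_i$. ∎

### A.4 Proof of Lemma 3

Suppress $i$, and consider only items in $A$. Let $M^*$ be the undiscounted margin of the item purchased, with $M^*=0$ if there is no purchase. A purchase produces net payment $\sigma+\frac{24}{25}M^*$.

The buyer purchases whenever some item qualifies. Considering the qualifying item with the smallest index shows that the expected contribution from $\sigma$ is at least

$$\sum_{j\in A}\sigma q_j\prod_{l<j}(1-q_l). \tag{8}$$

It remains to bound $\mathbb E[M^*]$.

**One qualifying item.** Item $j$ gives utility at least $M_j/25$ if it qualifies, and less than $M_j/25$ otherwise. A purchased item that does not qualify must therefore have a larger margin than every qualifying item. In particular, if $j$ is the only qualifying item, then $M^*\ge M_j$.

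**Two qualifying items.** Condition on all margins and on exactly $j$ and $l$ qualifying, with $M_j\ge M_l$. We claim that

$$\mathbb E[M^*\mid\text{this conditioning}]\ge\tfrac14(M_j+M_l). \tag{9}$$

This is immediate if $M_j=0$. Otherwise put $a=M_l/M_j\in[0,1]$. We always have $M^*\ge M_l$, and $M^*\ge M_j$ unless the buyer chooses $l$. Choosing $l$ requires utility at least $M_j/25$, or

$$X_l\ge\kappa_l+\mu,\qquad \mu:=\frac{24M_l+M_j}{25}.$$

Optimality of $M_l$ gives $\mu G_l(\kappa_l+\mu)\le M_lG_l(\kappa_l+M_l)$. By independence, the conditional probability of choosing $l$ is at most $M_l/\mu=25a/(1+24a)$. The left side of (9) is therefore at least

$$M_j\left[a+\frac{(1-a)^2}{1+24a}\right].$$

The bracket is at least $(1+a)/4$ exactly when $76a^2-29a+3\ge0$. This quadratic has negative discriminant, proving (9).

**Adding the contributions.** Let $N_j$ count the qualifying items in $A\setminus\{j\}$. It is independent of $(M_j,X_j)$, and $\mathbb E[M_j\mathbf 1\{j\text{ qualifies}\}]=S_j(\kappa_j)$. The two cases give

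$$\mathbb E[M^*]\ge\sum_{j\in A}S_j(\kappa_j)\Big(\Pr[N_j=0]+\tfrac14\Pr[N_j=1]\Big).$$

Put $z=\Pr[N_j=0]\ge1-d\ge5/9$. Since $q/(1-q)\ge-\ln(1-q)$,

$$\Pr[N_j=1]=z\sum_{l\in A\setminus\{j\}}\frac{q_l}{1-q_l}\ge z\ln\frac1z .$$

The function $z+\frac14z\ln(1/z)$ increases on $(0,1]$, and $\ln(9/5)>7/12$. Hence

$$\frac{24}{25}\,\mathbb E[M^*]\ge\frac{24}{25}\cdot\frac59\Big(1+\frac7{48}\Big)\sum_{j\in A}S_j(\kappa_j)
=\frac{11}{18}\sum_{j\in A}S_j(\kappa_j).$$

Adding (8) completes the proof. ∎

### A.5 Proof of Lemma 4

**Optimal margins.** Consider one buyer–item pair. The function $G$ is upper semicontinuous, so $\mu G(\kappa+\mu)$ attains its maximum on $[0,H]$. Let $Q(\kappa)$ be the convex hull of the probabilities $G(\kappa+\mu)$ over maximizing margins. Every point of $Q(\kappa)$ is obtained by mixing two such margins.

The correspondence $Q$ has a closed graph. To see this, let $\kappa_k\to\kappa$, and let $\mu_k$ be maximizing margins with $\mu_k\to\mu$ and $G(\kappa_k+\mu_k)\to q$. Then $\mu q=S(\kappa)$ and $G(\kappa+\mu)\ge q$.

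If $\mu>0$, optimality forces $G(\kappa+\mu)=q$, so $q\in Q(\kappa)$. If $\mu=0$, then $S(\kappa)=0$ and every margin is optimal. The margins $0$ and $H$ give probabilities $G(\kappa)\ge q$ and $0$, so again $q\in Q(\kappa)$. Passing to subsequences extends this conclusion to mixtures of two margins.

**The fixed point.** On the box

$$(\tau,\sigma,q)\in[0,2nH]^m\times[0,H]^n\times[0,1]^{nm},$$

consider the correspondence

$$\tau_j'=\sum_iw_{ij},\qquad
\sigma_i'\in\arg\max_{0\le y\le H}y\,(d_i-4/9),\qquad
q_{ij}'\in Q_{ij}(\tau_j+\sigma_i).$$

The functions $w_{ij}$ and $d_i$ are continuous, and $0\le w_{ij}\le2H$. The correspondence maps the box into itself, has nonempty convex values, and has a closed graph. Kakutani's theorem supplies a fixed point, which satisfies (b).

If $d_i>4/9$, then $\sigma_i=H$. No item could then qualify for buyer $i$, a contradiction. If $d_i<4/9$, then $\sigma_i=0$. This proves (a). Holding $\tau=0$ throughout proves the last assertion. ∎

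### A.6 Proof of Theorems 1 and 2

The first inequality in each theorem follows from Proposition 1. The minima exist because $V$ is continuous and is at least the sum of its arguments.

**Bounded values.** Use the prices (4). Buyer balance gives $\sigma_id_i=\frac49\sigma_i$, so

$$\sum_jw_{ij}=\frac49\Big[\sigma_i+\frac{11}8\sum_jS_{ij}(\kappa_{ij})\Big]. \tag{10}$$

For one buyer, take $\tau=0$ in Lemma 4. Lemma 3 and (10) give revenue at least $\frac49V(0,\sigma)$.

For many buyers, impose both balance conditions and fix any order. Let $P_j$ be the probability that item $j$ is sold. It is available to any given buyer with probability at least $1-P_j$. The set available to a buyer is independent of her own values and margins. Lemma 3 therefore gives

$$\text{revenue}\ge\sum_j\Big[\tau_jP_j+(1-P_j)\sum_iw_{ij}\Big]=\sum_j\tau_j .$$

By (10) and item balance,

$$V(\tau,\sigma)=\sum_j\tau_j+\frac94\sum_{i,j}w_{ij}=\frac{13}4\sum_j\tau_j .$$

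The price distribution does not depend on the order. For each order, some deterministic realization earns at least its mean revenue.

**Unbounded values.** Replace each value by $\min\{X_{ij},L\}$. As $L\to\infty$, the truncated monopoly profits increase to $S_{ij}$. Convergence is uniform on compact sets because these functions are 1-Lipschitz. The costs minimizing the truncated bounds lie in a fixed compact set, since their sum is at most $V(0,0)$. Thus each truncated minimum converges to the original minimum.

Apply the prices designed for the truncated market to the true values. Suppose $i$ buys $j$ in the truncated market and no value other than $X_{ij}$ exceeds $L$. Then $i$ also buys $j$ in the true market. By independence, the expected revenue lost in any order is at most

$$\Big(\sum_{i,j}S_{ij}(0)\Big)\Big(\sum_{i,j}\Pr[X_{ij}>L]\Big),$$

which tends to zero. ∎

### A.7 Proof of Theorem 3

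Let $r_0=\sup_tt\Pr[Z\ge t]$, and let $S_j$ now denote the monopoly profit for $Y_j$. If any of these quantities is infinite, so is $\mathrm{PRev}$. If $r_0=0$, Theorem 1 applies. Assume that neither case holds.

**Two pricing bounds.** A uniform price shows that $r_0\le\mathrm{PRev}$. Adding $Z$ to every value preserves the buyer's ranking of items and can only increase participation. If $\sigma$ minimizes $\sigma+\frac{11}8\sum_jS_j(\sigma)$, Theorem 1 therefore gives

$$\sigma+\frac{11}8\sum_jS_j(\sigma)\le\frac94\mathrm{PRev},\qquad
\sum_jS_j(\sigma)\le\frac{18}{11}\mathrm{PRev}. \tag{11}$$

**The upper bound.** Choose $r_j>S_j(\sigma)$, put $r=\sum_{j\ge1}r_j$, and score $Y_j$ as in Section 4.1 with cost $\sigma$. Give $Z$ a score $s_0$ of density $\lambda=3r_0/2$, so that $Z\le r_0/(\lambda s_0)$. Define the favorite and $\beta$ from all $m+1$ scores.

As a function of $(Z,Y)$, utility is nonnegative and convex, with subgradient $(x_0,x)$ where $x_0=\sum_{j\ge1}x_j$. Thus (1) holds in all $m+1$ coordinates. Writing $I_0,\dots,I_m$ for the corresponding integrals,

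$$p\le\sigma+\beta+\sum_{j\ge1}\big[x_j(Y_j-\sigma-\beta)-\mathbf 1\{f=j\}I_j\big]+\big[x_0Z-\mathbf 1\{f=0\}I_0\big].$$

The proofs of Lemmas 1 and 2 bound the expectation of the $j$th bracket by $r_j$ for $j\ge1$. They also give $\mathbb E[\beta]\le\frac38(r+\lambda)$.

For the last bracket, apply the layer argument without a shadow price. Every cutoff is at most $1/\lambda$ and $\Phi$ is nondecreasing, so its expectation is at most $r_0\big(1+\mathbb E[\Phi(1/(\lambda g_0))]\big)$. Since $\Pr[g_0\le t]\le rt$,

$$\mathbb E\Big[\Phi\Big(\frac1{\lambda g_0}\Big)\Big]\le r\int_0^{1/\lambda}\Phi\Big(\frac1{\lambda t}\Big)dt=\frac r{2\lambda}.$$

Collecting terms gives

$$\mathrm{OPT}\le\sigma+\frac{11}8r+\frac r3+\frac{25}{16}r_0 .$$

Let $r_j\downarrow S_j(\sigma)$ and apply (11). The resulting factor is

$$\frac94+\frac6{11}+\frac{25}{16}=\frac{767}{176}<4.36. \qquad ∎$$
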